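\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{properties}[theorem]{Properties}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{data}[theorem]{Data}
\newtheorem{choices}[theorem]{Choices and Notations}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Oo}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\jet}{\mathrm j}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}

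\begin{document}

\title[Generic unique continuation]{Generic unique continuation for elliptic operators and the Schwartz Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary linear elliptic system with smooth coefficients and prove that it acquires the weak unique continuation property when a generic smooth real potential is added. Nothing is assumed about the order, the rank, or the multiplicity of the characteristics, and the statement persists for H\"older continuous coefficients. The potentials may be replaced by other families of lower order terms, including families which preserve a given solution of the adjoint equation.

As an application, we disprove the conjecture of L.~Schwartz (1956) that an elliptic operator and its formal adjoint have equally many inner solutions. In every dimension $n\ge2$ we find elliptic operators which have unique continuation on every connected open set, while their formal adjoints have solutions of compact support. They can be first order systems or, for $n\ge3$, real scalar operators of order four.
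\end{abstract}

\maketitle

\section*{Preface}

Unique continuation is usually derived from conditions on the principal symbol, and these conditions do not distinguish an operator from its formal adjoint. Here we leave the principal symbol as it is, however bad, and obtain unique continuation from the lower order terms. Lower order terms can tell an operator from its adjoint. In this way we also learn that unique continuation is a one-sided property.

\section*{Introduction}

\subsection*{Unique continuation in global analysis}
An elliptic differential operator $A$ has the \emph{weak unique continuation property} (weak UCP) if, on every connected open set, a solution of $Av=0$ which vanishes on a nonempty open subset vanishes identically. This holds for analytic coefficients, for real scalar operators of second order (N.~Aronszajn \cite{Ar}), for operators with simple characteristics (A.P.~Calder\'on \cite{Ca}), and for operators of Dirac type. It does not hold in general. In 1961 A.~Pli\'s \cite{Pl61} found an elliptic operator with smooth coefficients which annihilates a nonzero function of compact support. For H\"older coefficients, weak UCP fails already in order two, by examples of Pli\'s \cite{Pl63}, K.~Miller \cite{Mi} and N.~Mandache \cite{Man}.

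On a compact manifold $M_0$ with boundary, the failure is measured by the finite-dimensional space of \emph{inner solutions}
\[
Z_0(A):=\{v\in H^d_0(M_0);\ Av=0\},\qquad d=\text{order of }A .
\]
The spectral flow formula of B.~Boo\ss-Bavnbek and C.~Zhu \cite[Section 4.5]{BZ} requires $\dim Z_0$ to be constant along a curve of formally self-adjoint operators. For general families, the continuity theorem for Calder\'on projections in \cite{BDZZ} requires this of two numbers,
\[
k=\dim Z_0(A)\qquad\text{and}\qquad l=\dim Z_0(A^t),
\]
where $A^t$ is the formal adjoint. See \cite{BL,BLZ} for the place of these hypotheses in the theory of boundary value problems.

\subsection*{The Schwartz Conjecture}
In \cite[remark after Proposition 4.5.2]{BZ} the equality $k=l$ is recorded as an open conjecture of L.~Schwartz \cite{Sch}. The question has a local form as well: does weak UCP for $A$ imply weak UCP for $A^t$? The first property is a uniqueness statement for $A$. The second is the hypothesis of the existence and approximation theorems for $A$ of B.~Malgrange \cite{Mal} and P.D.~Lax \cite{Lax}. For a counterexample one must prove unique continuation for an operator whose principal symbol admits non-uniqueness.

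\subsection*{Our results}
Let the dimension be $n\ge2$.
\begin{enumerate}
\item For every elliptic system $A$ with smooth coefficients, $A+b$ has weak UCP for a residual set of smooth real functions $b$ (Corollary \ref{c:potential}). This is a special case of our Main Theorem \ref{t:main}. It remains true for H\"older coefficients, so a generic potential repairs the second order examples just quoted (Theorem \ref{t:holder}).
\item If $A^tu=0$ and $u$ satisfies a mild regularity condition, then there are arbitrarily small lower order terms $V$ such that $A+V$ has weak UCP and still $(A+V)^tu=0$ (Theorem \ref{t:onesided}).
\item Both forms of the Schwartz Conjecture are false. For every $l\ge1$ there is an elliptic operator $A$ on $\R^n$ with weak UCP such that $\dim Z_0(A^t)=l$ on the unit ball. For $n\ge3$ it can be real and scalar of order four, which is the least possible order for such operators. For first order systems every pair $(k,l)$ occurs (Theorem \ref{t:schwartz}).
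\end{enumerate}

\subsection*{A solution as its own Carleman weight}
By Baire's Theorem we have to exclude that all small perturbations of an operator have a normalized solution $v$ which vanishes on a fixed ball. If we tolerate an error $e^{-\tau}$ on that ball, we can let $v$ depend analytically on the perturbation. At a typical perturbation the logarithmic derivative of $|v|+e^{-\tau}$ is bounded by a power of $\tau$. Now the derivative of $v$ in the direction of a small bump at $y$ solves the equation with a point source of strength $|v(y)|$. So we obtain a kind of Green's function which is bounded, in the mean, by a power of $\tau$ times $(|v(x)|+e^{-\tau})/|v(y)|$.

This Green's function differs from the usual one by solutions of the homogeneous equation, and only $O(\tau^{n-1})$ of these matter. Comparing a large minor of the two Green's functions bounds the variation of $\log|v|$. The bound is too small to let $|v|$ descend from $1$ to $e^{-\tau}$.

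\subsection*{Structure of presentation}
Part 1 proves the Main Theorem. Section \ref{s:basic} states it and reduces it to a local problem. Section \ref{s:sources} treats point sources for almost constant coefficients. Section \ref{s:variation} varies the solution, Section \ref{s:det} compares the minors, and Section \ref{s:proof} concludes. Part 2 applies the theorem to formal adjoints. Two general estimates are placed in the Appendix.

\subsection*{Relation to previous results}
If all coefficients may be changed, weak UCP can be achieved by analytic approximation. That argument says nothing for a fixed non-analytic principal part, and it produces UCP for $A$ and $A^t$ at the same time. We know of no earlier theorem of type (1). For recent positive results below Lipschitz regularity, under assumptions on the principal part, see C.~Jeznach \cite{Je}.

Several ingredients have predecessors. That a tiny random potential can lift the small singular values of a non-self-adjoint operator is a theme of J.~Sj\"ostrand's work \cite{Sj}; we do not use his results. Lemma \ref{l:logder} is a real version of Nevanlinna's lemma on the logarithmic derivative. Lemma \ref{l:widths} iterates a gain over thin shells, as in \cite{BH,KRS}. The operators of Section \ref{s:example} are variants of those of Pli\'s \cite{Pl61}, and the method there is his. We give the construction because we need lower bounds for the solution.

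\part{Generic unique continuation}

\section{Basic concepts and the Main Theorem}\label{s:basic}

Let $M$ be a second countable Riemannian manifold without boundary, of dimension $n\ge2$. Let $A$ be an elliptic differential operator of order $d\ge1$ with smooth coefficients, acting between sections of Hermitian bundles $E$ and $F$.

Let $S\subset M$ be an embedded hypersurface which is a closed subset, and put $\varrho:=\min\{1,\dist(\cdot,S)\}$. We allow $S=\emptyset$, and then $\varrho=1$. A smooth function on $M\setminus S$ is \emph{temperate} if near every point of $M$ each of its derivatives is $O(\varrho^{-N})$, with $N$ depending on the derivative.

\begin{ass}\label{a:Q}
We are given differential operators $Q_1,\dots,Q_p$ of order $<d$ from $E$ to $F$ over $M\setminus S$. Every point of $M$ lies in a trivializing chart in which
\[
Q_iv=\sum_{|\alpha|<d}\partial^\alpha(c_{i\alpha}v)
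\]
with temperate matrices $c_{i\alpha}$, and in which, for some $c,N>0$ and all vectors $e$,
\begin{equation}\label{e:nondeg}
\sum_{i,\alpha}|c_{i\alpha}(x)e|\ \ge\ c\,\varrho(x)^N|e|\qquad(x\notin S).
\end{equation}
\end{ass}

Let $\Bb$ be the Fr\'echet space of all $b\in C^\infty(M;\R^p)$ which vanish to infinite order on $S$. For $b\in\Bb$ put
\[
A_bv:=Av+\sum_{i=1}^pQ_i(b_iv).
\]
The coefficients of $A_b$ are smooth on all of $M$ and depend continuously on $b$.

\begin{theorem}[Main Theorem]\label{t:main}
Under Assumption \ref{a:Q}, the operator $A_b$ has weak UCP for all $b$ in a residual subset of $\Bb$.
\end{theorem}

The choice $S=\emptyset$, $p=1$, $Q_1=1$ gives

\begin{corollary}[Generic potentials]\label{c:potential}
If $E=F$, then $A+b$ has weak UCP for all $b$ in a residual subset of $C^\infty(M;\R)$.
\end{corollary}

We use the following standard facts, see \cite{Jo,Mo}.

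\begin{properties}\label{p:elliptic}
Let $\Kk$ be a compact set of homogeneous elliptic systems of order $d$ with constant coefficients. Let $U'\Subset U$ be bounded open subsets of $\R^n$, and let $k_*$ be a sufficiently large integer.
\begin{enumerate}
\item Let $P$ range over operators with smooth coefficients, bounded in $C^{k_*}(U)$, whose frozen principal parts lie in $\Kk$. Then, uniformly,
\[
\|h\|_{H^d(U')}\le C\bigl(\|Ph\|_{L^2(U)}+\|h\|_{H^{-n}(U)}\bigr),
\]
and $\|h\|_{C^d(U')}\le C\|h\|_{H^{-n}(U)}$ if $Ph=0$.
\item Let $U$ be a ball and let $P$ be close enough in $C^{k_*}(U)$ to some $P_0\in\Kk$. Then $P\colon H^{j+d}(U)\to H^j(U)$ has a right inverse for $j=0$ and for $j=-n-d$, and $P\colon H^d_0(U)\to L^2(U)$ is bounded below. The bounds are uniform.
\item If $P_0\in\Kk$ and $P_0h=0$ on $U$, then $\sup_{U'}|\partial^\alpha h|\le C^{|\alpha|+1}|\alpha|!\,\sup_U|h|$.
\end{enumerate}
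\end{properties}

For $P=\sum a_\alpha\partial^\alpha$ we write $P^{z,r}:=\sum r^{d-|\alpha|}a_\alpha(z+rx)\partial^\alpha$. On a fixed ball this operator differs by $O(r)$ in $C^{k_*}$ from the principal part of $P$ frozen at $z$. For a ball $D$, we denote by $\Lambda D$ the concentric ball with $\Lambda$ times the radius, and we put
\[
X_P(D):=\{h\in H^d(D);\ Ph=0\}.
\]

Fix a countable atlas as in Assumption \ref{a:Q}. Let $B$ be a rational coordinate ball such that $8B$ is relatively compact in its chart and has diameter $\le1$. Let $\Oo(B)$ be the set of $b\in\Bb$ for which $A_b\colon H^d(8B)\to L^2(8B)$ is surjective and is bounded below on $H^d_0(8B)$. This set is open. By rescaling and Property (2), it contains a given $b$ when $B$ is a small enough ball around a given point.

Next let $K,Z\subset B$ be disjoint rational balls of equal radius. Let $\Phi(v)$ be the integral of one fixed component of $v$ over $\frac12K$, and let $N$ be an integer. Denote by $\Ff$ the set of $b\in\Oo(B)$ for which there is a $v$ with
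\begin{equation}\label{e:bad}
v\in X_{A_b}(8B),\qquad\|v\|_{H^d(8B)}\le N,\qquad v|_Z=0,\qquad\Phi(v)=1 .
\end{equation}
By weak compactness, $\Ff$ is closed in $\Oo(B)$. If $A_b$ does not have weak UCP, then the support of some solution has a boundary point inside the domain of that solution. Taking $B$ around this point, we see that $b$ belongs to one of the countably many sets $\Ff$.

So it suffices to prove that no $\Ff$ has an interior point $b$. Replacing $A$ by $A_b$ and rotating the coordinates, we have to derive a contradiction from the following data.

\begin{data}\label{d:data}
The set $\Ff$ is a neighbourhood of $0$ in $\Bb$, and $Z$ is the translate of $K$ by a positive multiple of the first basis vector $e_1$.
\end{data}

From now on $\Kk$ is the set of principal parts of $A$ frozen at points of $\overline{8B}$. The letter $\tau$ denotes a parameter, and all statements are made for sufficiently large $\tau$. Constants $c,C>0$ and exponents $q$ do not depend on $\tau$.

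\section{Point sources for almost constant coefficients}\label{s:sources}

Put $I:=[0,1]^n$, $I':=I+3e_1$ and $\Lambda_0:=10n$. Let $D_\Lambda$ be the ball of radius $\Lambda$ around $0$. A \emph{unit point source} at $y$ is a distribution $\sum_{|\alpha|<d}p_\alpha\partial^\alpha\delta_y$ with vector coefficients such that $\sum|p_\alpha|=1$. For an integer $L\ge1$ put
\[
J:=\binom{L+n-1}{n-1}.
\]
We show that every large subset of $I$ carries $J$ sources which can be told apart from every large subset of $I'$.

\begin{lemma}[Interpolation by solutions]\label{l:interpolation}
Every measurable $Y\subset I$ with $|Y|\ge1/3$ contains distinct points $y_1,\dots,y_J$ with the following property. For $P_0\in\Kk$ and any vectors $w_{j\alpha}$ of length $\le1$, the transposed equation $P_0^Tw=0$ has a polynomial solution with
\[
\partial^\alpha w(y_j)=w_{j\alpha}\quad(j\le J,\ |\alpha|<d),\qquad\|w\|_{C^d(D_{\Lambda_0})}\le C^L .
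\]
Here $C$ depends only on $\Kk$.
\end{lemma}

\begin{proof}
Some hyperplane $x_n=\mathrm{const}$ meets $Y$ in a set $Y_0$ of $(n-1)$-dimensional measure $\ge1/3$. The polynomials of degree $\le L$ in $x_1,\dots,x_{n-1}$ form a space of dimension $J$. Choose $y_1,\dots,y_J\in Y_0$ such that the modulus of the corresponding Vandermonde determinant is at least half of its supremum, which is positive. The Lagrange polynomials $\ell_j$ then satisfy $|\ell_j|\le2$ on $Y_0$. The Remez inequality \cite{BG} bounds a polynomial of degree $L$ on the unit cube by $C^L$ times its supremum on any subset of measure $\ge1/3$. So the coefficients of $\ell_j$ are at most $C^L$.

Since $\ell_j(y_j)=1$, there is a vector polynomial $p_j$ of degree $<d$, with coefficients at most $C^L$, such that $\ell_j^dp_j$ has the prescribed derivatives at $y_j$. This product vanishes to order $d$ at the other points. Hence $w_0:=\sum\ell_j^dp_j$ has all the prescribed derivatives.

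Let $w$ solve $P_0^Tw=0$ with the Cauchy data of $w_0$ on the hyperplane. At a point of the hyperplane, the equation expresses each derivative with at least $d$ factors $\partial_n$ by derivatives of the same total order with fewer factors $\partial_n$. The coefficients in this recursion are bounded. Thus $w$ is a polynomial of degree at most $dL+d$, and its derivatives of order $m$ at that point are at most $C^{m+L}m!$. This gives the bound. On the hyperplane, $w$ and $w_0$ have the same derivatives of order $<d$.
\end{proof}

We recall the propagation of smallness for analytic functions (S.~Vessella \cite{Ve}, see \cite[Theorem 4]{AEWZ}). Suppose that $|\partial^\alpha h|\le H\,|\alpha|!\,(\rho R)^{-|\alpha|}$ on $D_{2R}$ for all $\alpha$, and that $Y\subset D_R$ has positive measure. Then
\begin{equation}\label{e:vessella}
\sup_{D_R}|h|\le C\Bigl(\frac1{|Y|}\int_Y|h|\Bigr)^\theta H^{1-\theta},
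\end{equation}
where $C$ and $\theta>0$ depend only on $n$, $\rho$ and $|Y|/|D_R|$.

\begin{lemma}[Independent responses]\label{l:responses}
There is a $c_1>0$, depending only on $\Kk$, with the following property. Let $L=\lfloor c_1\log\tau\rfloor$, and fix $\Lambda\ge\Lambda_0$. Let $Y\subset I$ and $Y'\subset I'$ have measure $\ge1/3$, and take $y_1,\dots,y_J$ from Lemma \ref{l:interpolation}. Assume that
\begin{enumerate}
\item $P$ has smooth coefficients and differs from some $P_0\in\Kk$ by $O(\tau^{-1/2})$ in $C^{k_*}(D_{2\Lambda})$;
\item $f_j\in L^2$ is supported in $y_j+D_{1/4}$ and differs by $O(\tau^{-1})$ in $H^{-n-d}$ from a unit point source $f_j^0$ at $y_j$.
\end{enumerate}
Then there are solutions of $Ph_j=f_j$ on $D_\Lambda$ such that
\[
\|h_j\|_{H^d(D_\Lambda)}\le C(1+\|f_j\|_{L^2}),\qquad\sup_{I'}|h_j|\le C,
\]
\[
\Bigl\|\sum\lambda_jh_j\Bigr\|_{L^2(Y')}\ge c\,\tau^{-1/4}\sum|\lambda_j|\qquad\text{for all }\lambda\in\C^J .
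\]
The constants $c,C$ may depend on $\Lambda$.
\end{lemma}

\begin{proof}
Let $R$ and $R_0$ be right inverses of $P$ and $P_0$, from $H^{-n-d}(D_{2\Lambda})$ to $H^{-n}(D_{2\Lambda})$. Put
\[
h_j:=Rf_j,\qquad h_j^0:=h_j+R_0\bigl(f_j^0-f_j+(P-P_0)h_j\bigr).
\]
Then $P_0h_j^0=f_j^0$. Both functions are bounded in $H^{-n}$, and their difference is $O(\tau^{-1/2})$ there. Property (1) gives the two upper bounds. Near $I'$ we have $Ph_j=0$ and $P_0(h_j^0-h_j)=(P-P_0)h_j$. So Property (1) also gives
\begin{equation}\label{e:freeze}
\|h_j-h_j^0\|_{L^2(I')}\le C\tau^{-1/2}.
\end{equation}

Let $\sum|\lambda_j|=1$, and put $h^0:=\sum\lambda_jh_j^0$ and $f^0:=\sum\lambda_jf_j^0$. By Lemma \ref{l:interpolation} we can choose $w$ with $\langle f^0,w\rangle=1$. Let $\chi$ be a cut-off function which equals $1$ near $I$ and is supported within distance $1$ of $I$. Then
\[
1=\langle h^0,P_0^T(\chi w)\rangle\le C_0^L\sup_{\supp d\chi}|h^0|,
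\]
where $C_0$ depends only on $\Kk$.

The set $D_{\Lambda_0}\setminus I$ is connected, and $P_0h^0=0$ there. By Properties (1) and (3) we may apply \eqref{e:vessella} along fixed chains of small balls from $I'$ to $\supp d\chi$, starting with a ball which contains a fixed portion of $Y'$. We get
\[
\sup_{\supp d\chi}|h^0|\le C\|h^0\|_{L^2(Y')}^\theta ,
\]
where $\theta$ depends only on $\Kk$. Hence $\|h^0\|_{L^2(Y')}\ge c\,C_0^{-L/\theta}$. Choose $c_1$ such that $C_0^{L/\theta}\le\tau^{1/4}$, and use \eqref{e:freeze}.
\end{proof}

\section{Variation of a solution with the perturbation}\label{s:variation}

We return to Data \ref{d:data}.

\begin{choices}\label{cn:bumps}
Choose $N_0$ such that on $8B\setminus S$ we have \eqref{e:nondeg} with exponent $N_0$, as well as $|c_{i\alpha}|+|\nabla c_{i\alpha}|\le C\varrho^{-N_0}$. Put $a:=12N_0+d+7$. Fix $0\le\beta\in C_0^\infty(D_1)$ with integral $1$, and put $\beta_z(x):=\tau^{an}\beta(\tau^a(x-z))$.

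Let $\nu=(i,z)$ run through the pairs with $i\le p$, $z\in2B\cap\tau^{-a}\Z^n$ and $\varrho(z)\ge\tau^{-6}$. Their number is bounded by a power of $\tau$. Put
\[
V_\nu v:=\tau^{-a'}Q_i(\beta_zv),\qquad V_t:=\sum_\nu t_\nu V_\nu .
\]
We fix $a'$ so large that two conditions hold. First, the coefficients of $V_t$ are $O(\tau^{-1})$ in $C^{k_*}$ for all complex $t$ with $|t_\nu|\le5$. Second, for all $t$ in the real cube $|t_\nu|\le1$ we have $A+V_t=A_b$ with $b\in\Ff$. The latter is possible because a basic neighbourhood of $0$ in $\Bb$ restricts only finitely many derivatives.
\end{choices}

\begin{proposition}[A solution with controlled variations]\label{p:variation}
There are a real $t$ with $|t_\nu|\le1$ and functions $v,\dot v_\nu\in H^d(4B)$ such that, with $P:=A+V_t$,
\begin{equation}\label{e:v}
Pv=0,\qquad\|v\|_{H^d(4B)}\le C,\qquad\|v\|_{L^2(Z)}\le Ce^{-2\tau},\qquad|\Phi(v)|\ge\tfrac12,
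\end{equation}
and $P\dot v_\nu=-V_\nu v$ and $\|\dot v_\nu\|_v\le\tau^q$ for all $\nu$. Here
\[
\|w\|_v:=\|w\|_{H^d(4B)}+\int_{2B}\frac{|w|}{|v|+e^{-\tau}}\,dx .
\]
\end{proposition}

\begin{proof}
Let $G_0\colon L^2(8B)\to H^d(8B)$ be a right inverse of $A$. The coefficients of $V_t$ are supported in $3B$. So $R_t:=(1+G_0V_t)^{-1}$ is defined on $H^d(4B)$, is holomorphic for $|t_\nu|<5$, and has norm $\le2$. It satisfies $(A+V_t)R_t=A$. By Lemma \ref{l:widths} there is a subspace $X_\tau\subset X_A(4B)$ of dimension $\le C\tau^{n-1}$ such that
\[
\dist(h|_{4B},X_\tau)\le e^{-2\tau}\|h\|_{H^d(8B)}\qquad\text{for all }h\in X_A(8B).
\]

For $t$ in the real cube, let $h_t\in X_\tau$ be the minimizer of
\[
\|h\|^2_{H^d(4B)}+e^{4\tau}\|R_th\|^2_{L^2(Z)}+e^{4\tau}|\Phi(R_th)-1|^2 ,
\]
and put $v_t:=R_th_t$. The minimum is at most $C$. Indeed, let $v^*$ be a solution for $A+V_t$ as in \eqref{e:bad}. Then $h^*:=v^*+G_0V_tv^*$ lies in $X_A(8B)$, has norm $\le2N$, and satisfies $R_t(h^*|_{4B})=v^*|_{4B}$. Its best approximation in $X_\tau$ is a competitor with bounded value. So $\|h_t\|\le C$, and every $v_t$ satisfies \eqref{e:v}.

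Define $\Gamma_t\colon X_\tau\to L^2(Z)\oplus\C$ by $\Gamma_th:=(R_th|_Z,\Phi(R_th))$. The minimizer solves
\[
(1+e^{4\tau}\Gamma_{\bar t}^*\Gamma_t)h_t=e^{4\tau}\Gamma_{\bar t}^*(0,1).
\]
The matrix and the right hand side are holomorphic in $t$. Let $\mathsf d(t)$ be the determinant of the matrix. For real $t$ we have $\mathsf d(t)\ge1$. By Cramer's rule, $\mathsf d(t)$ and $\mathsf d(t)h_t$ are holomorphic for $|t_\nu|<5$ and bounded by $e^T$, where $T=C\tau^n\ge\tau$. By Property (1) the same holds for $\mathsf d(t)v_t(x)$, for every $x\in2B$.

We apply Lemma \ref{l:logder}, in the variable $t_\nu$, to the components of $v_t(x)$ and to the coordinates of $h_t$ in an orthonormal basis. Then we integrate over $x$ and the remaining variables. It follows that the mean over the real cube of
\[
\sum_\nu\Bigl(\|\partial_{t_\nu}h_t\|_{H^d(4B)}+\int_{2B}\frac{|\partial_{t_\nu}v_t|}{|v_t|+e^{-\tau}}\,dx\Bigr)
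\]
is bounded by a power of $\tau$. Choose a $t$ where this sum does not exceed its mean. Put $v:=v_t$ and
\[
\dot v_\nu:=\partial_{t_\nu}v_t=R_t(\partial_{t_\nu}h_t-G_0V_\nu v).\qedhere
\]
\end{proof}

We keep $P$ and $v$ until the end of the proof of the Main Theorem.

\begin{lemma}[Sources of strength $|v|$]\label{l:sources}
Let $\tau^{-1}\le r\le\tau^{-1/2}$, and let $y\in B$ satisfy $|v(y)|\ge e^{-\tau}$. Then there are $f$ and $w$ with $Pw=f$ on $4B$ and
\[
\|f\|_{L^2}\le\tau^q,\qquad\|w\|_v\le\tau^q/|v(y)|,
\]
such that $f(y+r\,\cdot)$ is supported in $D_{1/4}$ and differs by $O(\tau^{-1})$ in $H^{-n-d}$ from a unit point source at $0$.
\end{lemma}

\begin{proof}
Start at $y$. As long as there is a point within distance $\tau^{-4}$ where $|v|$ is more than twice as large, move to that point. Since $|v|\le C$ on $3B$, we stop after at most $C\tau$ steps. We reach a point $y^*$ with $|y^*-y|\le C\tau^{-3}$ and $H:=|v(y^*)|\ge|v(y)|$, such that $|v|\le2H$ within distance $\tau^{-4}$ of $y^*$.

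By rescaling and Property (1), on the ball of radius $\tau^{-5}$ around $y^*$ we have
\[
|\nabla^jv|\le C\tau^{4j}H\quad(j\le d),\qquad\text{and hence}\qquad|v|\ge H/2 .
\]
As $S$ is a smooth hypersurface, this ball contains $\supp\beta_z$ for some $z$ admitted in Choices and Notations \ref{cn:bumps}. By \eqref{e:nondeg} there is an $i$ with
\[
\kappa:=\sum_\alpha r^{-n-|\alpha|}|c_{i\alpha}(z)v(z)|\ \ge\ c\,r^{-n}\tau^{-6N_0}H .
\]
Put $f:=\kappa^{-1}Q_i(\beta_zv)$ and $w:=-\kappa^{-1}\tau^{a'}\dot v_{(i,z)}$. Then $Pw=f$, and the two norm bounds hold with a new exponent $q$.

The function $\tilde\beta:=r^n\beta_z(y+r\,\cdot)$ is a probability density supported within distance $C\tau^{-2}$ of $0$, and
\[
f(y+r\,\cdot)=\kappa^{-1}\sum_\alpha r^{-n-|\alpha|}\,\partial^\alpha\bigl(\tilde\beta\cdot(c_{i\alpha}v)(y+r\,\cdot)\bigr).
\]
Recall that $H^{n+d}\subset C^d$. On $\supp\beta_z$ we have $|\nabla(c_{i\alpha}v)|\le C\tau^{6N_0+4}H$. So replacing $c_{i\alpha}v$ by its value at $z$ causes an error in $H^{-n-d}$ of at most $Cr^{-d}\tau^{12N_0+4-a}\le C\tau^{-3}$. Replacing then $\tilde\beta$ by $\delta_0$ causes an error of at most $C\tau^{-2}$. What remains is a unit point source.
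\end{proof}

\section{The determinant inequality}\label{s:det}

Let $\tau^{-1}\le r\le\tau^{-1/2}$ and $1\le\sigma\le\tau$.

\begin{definition}
A \emph{cell} is a cube $z+rI\subset B$ with $z\in3r\Z^n$. A \emph{link} with corner $z$ consists of two cells $z+rI$ and $z+rI'$, measurable subsets $Y$ and $Y'$ which fill at least a third of the respective cell, and numbers $\mu,\mu'\in[0,\sigma]$ such that
\[
|v|\ge e^{-\mu}\ \text{ on }Y,\qquad|v|\le e^{-\mu'}\ \text{ on }Y'.
\]
\end{definition}

Our key estimate bounds the total descent of $\log|v|$ over all links.

\begin{proposition}[Determinant inequality]\label{p:det}
There are constants $C_1,C_2$ such that, for all large $\tau$, all $r$ and $\sigma$ as above, and every family of links with distinct corners,
\begin{equation}\label{e:det}
\sum_{\text{links}}\bigl(\mu'-\mu-C_1\log\tau\bigr)\ \le\ C_2\,\frac{\sigma^n}{(\log\tau)^{n-1}} .
\end{equation}
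\end{proposition}

\begin{proof}
A constant $\Lambda\ge2\Lambda_0$ will be fixed in Step 2. The family splits into at most $C\Lambda^n$ subfamilies whose corners have mutual distance $\ge3\Lambda r$. It suffices to treat one of these.

Since $P$ is close to $A$, it is uniformly bounded below on $H^d_0(8B)$, and it has a uniformly bounded right inverse $G\colon L^2(8B)\to H^d(8B)$. Take $L$ and $J$ as in Lemma \ref{l:responses}, and put $J':=\lfloor J/2\rfloor$. Then $J'\ge c(\log\tau)^{n-1}$, with $c$ independent of $\Lambda$.

\smallskip
\emph{Step 1. Sources and receivers.} Consider a link with corner $z$, and put $U_z:=z+rD_\Lambda$. Apply Lemma \ref{l:widths} to the balls $z+rD_{\Lambda_0}\subset U_z$. We obtain a subspace $\Xi\subset L^2(Y')$ of dimension $\le J'$ such that
\begin{equation}\label{e:Xi}
\dist_{L^2(Y')}(h,\Xi)\le\tau^{-c_2\log(\Lambda/\Lambda_0)}\|h\|_{H^d(U_z)}\qquad\text{for all }h\in X_P(U_z).
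\end{equation}
Here $c_2>0$ does not depend on $\Lambda$.

Choose $J$ points of $Y$ by the rescaled Lemma \ref{l:interpolation}. At these points, Lemma \ref{l:sources} provides pairs $f_j,w_j$. Lemma \ref{l:responses}, applied to $P^{z,r}$, provides solutions of $Ph_j=f_j$ on $U_z$ with
\[
\Bigl\|\sum\lambda_jh_j\Bigr\|_{L^2(Y')}\ge c\,r^{d+n/2}\tau^{-1/4}\sum|\lambda_j|\ge\tau^{-d-n}\sum|\lambda_j| .
\]
Since $J-\dim\Xi\ge J'$, there are $J'$ linear combinations of the $h_j$ which are orthonormal in $L^2(Y')$ and orthogonal to $\Xi$. We form the same combinations of the $f_j$ and of the $w_j$.

We do this for all links and number the resulting triples $(h_i,f_i,w_i)$ by $i=1,\dots,m$. Thus $m$ is $J'$ times the number of links. Write $U_i,Y_i',\mu_i,\mu_i'$ for the data of the link to which $i$ belongs, and put $g_i:=1_{Y_i'}h_i$. The $g_i$ are orthonormal in $L^2(B)$. For some $q$ we have
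\begin{equation}\label{e:poly}
m,\ \|f_i\|_{L^2},\ \|h_i\|_{H^d(U_i)},\ \|g_i\|_{L^\infty}\le\tau^q,\qquad\|w_i\|_v\le\tau^qe^{\mu_i}.
\end{equation}
The exponent $q$ does not depend on $\Lambda$, because $\Lambda$ has entered only through constant factors, and these are at most $\tau$ for large $\tau$.

\smallskip
\emph{Step 2. Lower bound.} Consider the matrix $\mathsf G_{ij}:=(Gf_j,g_i)_{L^2}$. If $i$ and $j$ belong to the same link, then $Gf_j-h_j\in X_P(U_i)$. Otherwise $f_j$ vanishes on $U_i$, so that $Gf_j\in X_P(U_i)$. Since $g_i$ is orthogonal to the space $\Xi$ of its link, \eqref{e:Xi} and \eqref{e:poly} give
\[
|\mathsf G_{ij}-\delta_{ij}|\le C\tau^{q-c_2\log(\Lambda/\Lambda_0)}.
\]
Fix $\Lambda$ with $c_2\log(\Lambda/\Lambda_0)\ge2q+1$. Then $\|\mathsf G-1\|\le1/2$. For the weighted matrix $\widetilde{\mathsf G}_{ij}:=e^{\mu_i'}\mathsf G_{ij}e^{-\mu_j}$ we conclude that
\begin{equation}\label{e:lower}
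|\det\widetilde{\mathsf G}|\ge2^{-m}\exp\Bigl(J'\sum_{\text{links}}(\mu'-\mu)\Bigr).
\end{equation}

\smallskip
\emph{Step 3. Upper bound.} We split $\widetilde{\mathsf G}=\mathsf W+\mathsf H$, where
\[
\mathsf W_{ij}:=e^{\mu_i'-\mu_j}(w_j,g_i),\qquad\mathsf H_{ij}:=e^{\mu_i'-\mu_j}(Gf_j-w_j,g_i).
\]
On $Y_i'$ we have $e^{\mu_i'}\le2/(|v|+e^{-\tau})$. So \eqref{e:poly} gives $|\mathsf W_{ij}|\le2\tau^{2q}$, and $\|\mathsf W\|\le2\tau^{3q}$.

The functions $e^{-\mu_j}(Gf_j-w_j)$ lie in $X_P(4B)$ and have norm $\le C\tau^q$. Hence $\mathsf H$ factors as
\[
\C^m\longrightarrow X_P(4B)\longrightarrow X_P(2B)\longrightarrow\C^m .
\]
The first map has norm $\le C\tau^{2q}$, the second is restriction, and the third has norm $\le e^\sigma$. By Lemma \ref{l:widths}, the singular values of $\widetilde{\mathsf G}$ satisfy
\[
s_j(\widetilde{\mathsf G})\le\|\mathsf W\|+s_j(\mathsf H)\le C\tau^{3q}\bigl(1+e^{\sigma-cj^{1/(n-1)}}\bigr).
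\]
For $j\le(2\sigma/c)^{n-1}$ the last bracket is at most $2e^\sigma$. The product of the remaining brackets is bounded. Therefore
\[
|\det\widetilde{\mathsf G}|\le(C\tau^{3q})^me^{C\sigma^n}.
\]
Comparing with \eqref{e:lower} and dividing the logarithms by $J'$, we obtain \eqref{e:det} with $C_1=3q+1$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{e:v} and Property (1) there is a ball $K'\subset\frac34K$, with radius independent of $\tau$, on which $|v|\ge c$. On its translate $Z'\subset\frac34Z$ we have $|v|\le e^{-\tau}$.

Let $\e,\eta>0$ be small constants, to be chosen below. The sets
\[
B_\sigma:=\{x\in B;\ e^{-\sigma}<|v(x)|<e^{-\sigma/2}\},\qquad\sigma=2^{-i}\tau,\quad0\le i\le1/\eta,
\]
are disjoint, and $|B|\le1$. Fix one such $\sigma$ with $|B_\sigma|\le\eta$, and put
\[
r:=\e\,\frac{\log\tau}{\sigma}.
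\]
For large $\tau$ these values of $r$ and $\sigma$ are admitted in Proposition \ref{p:det}.

Let $\psi$ be the function $-\log|v|$, truncated to the interval $[\sigma/2,\sigma]$. To each cell we assign a \emph{level} $\mu\in[\sigma/2,\sigma]$ such that each of the sets $\{\psi\le\mu\}$ and $\{\psi\ge\mu\}$ fills at least a third of the cell. A median will do, but we take an endpoint of the interval whenever that is possible. If it is not possible, then $B_\sigma$ fills more than a third of the cell. So at most $3\eta r^{-n}$ cells have a level strictly between $\sigma/2$ and $\sigma$.

Cells in $K'$ have level $\sigma/2$, and cells in $Z'$ have level $\sigma$. There are $R\ge c_0r^{1-n}$ rows of cells in direction $e_1$ which run from $K'$ to $Z'$, where $c_0$ does not depend on $\e$ or $\eta$. Each of these rows contains a segment which starts at level $\sigma/2$, ends at level $\sigma$, and has only strictly intermediate levels in between.

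Consider two consecutive cells of such a segment, with levels $\mu$ and $\mu'$. Then $\mu<\sigma$ and $\mu'>\sigma/2$. Hence $|v|\ge e^{-\mu}$ on the part $\{\psi\le\mu\}$ of the first cell, and $|v|\le e^{-\mu'}$ on the part $\{\psi\ge\mu'\}$ of the second. So the two cells form a link.

We obtain at most $R+3\eta r^{-n}$ links, and the sum of their differences $\mu'-\mu$ is $R\sigma/2$. By \eqref{e:det},
\[
R\Bigl(\frac\sigma2-C_1\log\tau\Bigr)-3\eta\,r^{-n}C_1\log\tau\ \le\ C_2\frac{\sigma^n}{(\log\tau)^{n-1}} .
\]
Insert $\log\tau=r\sigma/\e$ and divide by $\sigma r^{1-n}$. For large $\tau$ we get
\[
\frac{c_0}4\le\frac{3C_1\eta}\e+C_2\e^{n-1}.
\]
The constants $c_0,C_1,C_2$ do not depend on $\e$ or $\eta$. Choosing first $\e$ and then $\eta$ small, we reach a contradiction. So Data \ref{d:data} cannot occur.
\end{proof}

For potentials, the proof needs much less than smoothness.

\begin{theorem}[H\"older coefficients]\label{t:holder}
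Let $M\subset\R^n$ be open and $0<\gamma<1$. Let $A$ be either
\begin{enumerate}
\item[(a)] an elliptic system $\sum_{|\alpha|\le d}a_\alpha\partial^\alpha$ with $a_\alpha\in C^\gamma_{\rm loc}$, acting on $H^d_{\rm loc}$, or
\item[(b)] an operator $\operatorname{div}(a\nabla\,\cdot)$ with a real symmetric positive definite matrix $a\in C^\gamma_{\rm loc}$, acting on $H^1_{\rm loc}$.
\end{enumerate}
Then $A+b$ has weak UCP for all $b$ in a residual subset of $C^\infty(M;\R)$.
\end{theorem}

\begin{proof}
We follow the preceding proof with $S=\emptyset$ and $Q_1=1$. Outside Lemma \ref{l:responses}, we used the regularity of $A$ only for interior $C^1$ bounds on solutions, for a right inverse and a lower bound on small balls, and for Lemma \ref{l:widths}. The $C^1$ bounds are now Schauder estimates \cite{Mo}. In case (a) the other facts need only continuous coefficients.

In case (b) we read $H^1$ for $H^d$, and we let $\Oo(B)$ consist of those $b$ for which $-A-b$ is coercive on $H^1_0(8B)$. This gives the right inverse. For a solution $h$ and a real cut-off function $\chi$ we have
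\[
\bigl(-(A+b)\chi h,\chi h\bigr)=\int|h|^2\,a\nabla\chi\cdot\nabla\chi .
\]
This yields \eqref{e:shell} with $1$ in place of $d$, and so Lemma \ref{l:widths}.

It remains to replace the first paragraph of the proof of Lemma \ref{l:responses}. There the coefficients of $P-P_0$ are now $O(\tau^{-\gamma/2})$ in $C^\gamma$. The rescaled sources of Lemma \ref{l:sources} are bounded in $L^1$, and they are bounded in $L^2$ by a fixed power of $\tau$. So $\|f_j\|_{L^s}\le C\tau^{\gamma/8}$ for a fixed $s>1$ close to $1$.

Let $h_j^1$ and $h_j^0$ be the convolutions of $f_j$ and $f_j^0$ with a fundamental solution of $P_0$. By the Calder\'on--Zygmund estimates and a Neumann series, $P$ has a bounded right inverse $R$ on $D_{2\Lambda}$, from $L^s$ to $W^{d,s}$ in case (a) and from $W^{-1,s}$ to $W^{1,s}$ in case (b). Put
\[
h_j:=h_j^1-R(P-P_0)h_j^1 .
\]
Then $Ph_j=f_j$, and $h_j-h_j^1=O(\tau^{-3\gamma/8})$ in $W^{d,s}$, respectively $W^{1,s}$.

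Near $I'$, the function $h_j^1$ is bounded in $C^d$ and $h_j^1-h_j^0=O(\tau^{-1})$. The interior Sobolev estimates, which hold for all exponents in $(1,\infty)$, give the two upper bounds of the lemma. They also give \eqref{e:freeze} with $\tau^{-3\gamma/8}$ in place of $\tau^{-1/2}$. Replace $c_1$ by $\gamma c_1$. The rest of the proof of the lemma then gives the lower bound $c\tau^{-\gamma/4}$, which suffices.
\end{proof}

\part{Applications to formal adjoints}

\section{Perturbations which preserve a solution of the adjoint}\label{s:onesided}

The coefficients are smooth again. Let $\jet u$ denote the $(d-1)$-jet of a section $u$ of $F$. We fix a Hermitian metric on the jet bundle $J^{d-1}F$.

\begin{definition}
A smooth solution of $A^tu=0$ on $M$ is \emph{temperate} if there is a hypersurface $S$ as in Section \ref{s:basic} with the following properties.
\begin{enumerate}
\item On each component of $M\setminus S$, either $u=0$ or $\jet u$ has no zeros.
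\item Near every point of $M$ we have $|\partial^\alpha u|\le C_\alpha\varrho^{-N_\alpha}|\jet u|$ outside $S$, for all $\alpha$.
\end{enumerate}
\end{definition}

\begin{theorem}[One-sided unique continuation]\label{t:onesided}
\textup{(a)} Assume that $d\ge2$ or $\operatorname{rank}F\ge2$. Let $u$ be a temperate solution of $A^tu=0$. Then there are operators $V$ of order $<d$, arbitrarily small in the $C^\infty$ topology, such that $A+V$ has weak UCP and $(A+V)^tu=0$.

\textup{(b)} For every elliptic $A$ there are arbitrarily small bundle maps $V$ such that $(A\oplus A)+V$ has weak UCP, while its formal adjoint annihilates $(u,0)$ for every local solution $u$ of $A^tu=0$.
\end{theorem}

\begin{proof}
(a) Over $M\setminus S$, let $\pi$ be the orthogonal projection of $J^{d-1}F$ onto the orthogonal complement of $\jet u$. It is temperate. It vanishes nowhere, because the jet bundle has rank $\ge2$. Choose finitely many sections $\theta_i$ of $\Hom(J^{d-1}F,E)$ which span each fibre, and put
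\begin{equation}\label{e:Q}
Q_i:=\jet^t\pi\theta_i^*,\qquad\text{so that}\qquad A_b^t=A^t+\sum b_i\theta_i\pi\,\jet .
\end{equation}
Then $A_b^tu=0$ for all $b\in\Bb$.

In a chart, $\jet^t\xi=\sum_{|\alpha|<d}\partial^\alpha(m_\alpha\xi)$, where $\xi\mapsto(m_\alpha\xi)_\alpha$ is a smooth fibrewise isomorphism. Thus $c_{i\alpha}=m_\alpha\pi\theta_i^*$ is temperate. For $e\ne0$ the vectors $\theta_i^*e$ span the fibre. Hence $\sum_i|\langle\theta_i^*e,\xi\rangle|\ge c|e||\xi|$, locally uniformly on $M$. Taking $\xi\neq 0$ in the range of $\pi$, we get \eqref{e:nondeg}. Now apply Theorem \ref{t:main}.

(b) Take $S=\emptyset$, and let the $Q_i$ be bundle maps which span $\Hom(E\oplus E,0\oplus F)$ at each point. Then \eqref{e:nondeg} holds, and $Q_i^t(u,0)=0$.
\end{proof}

Part (b), applied to the adjoint of the operator of Pli\'s, already disproves the conjecture. To reach scalar operators of order four we need temperate solutions.

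\section{Temperate solutions with compact support}\label{s:example}

The notation of this section is independent of Part 1.

\begin{proposition}[After Pli\'s]\label{p:example}
Let $m=2$ if $n\ge3$, and $m=8$ if $n=2$. For every $l\ge1$ there is a real scalar elliptic operator $P$ of order $2m$ on $\R^n$ with a real temperate solution of $Pu=0$. The support of $u$ lies in the open unit ball, and the set $\{\jet u\ne0\}$ has $l$ components with disjoint closures.
\end{proposition}

\begin{proof}
We first work on $\R_t\times\mathbb T^{n-1}_x$, where $\mathbb T=\R/2\pi\Z$. Put
\[
P_0:=\Delta^m-t^p\Delta_x^m+\Theta,\qquad(p,\Theta):=
\begin{cases}(1,\ \Delta_x\partial_{x_2}^2),&n\ge3,\\(12,\ -\partial_x^{14}),&n=2.\end{cases}
\]
The principal symbol is positive for $|t|<1$.

\smallskip
\emph{Step 1. Modes.} For $n=2$ let $\xi_k:=k^3$. For $n\ge3$ let $\xi_k:=(k^3,\eta_k,0,\dots,0)$, where $\eta_k$ is the integer part of $k^3(k^{1/2}-1)^{-1/2}$. Put $\kappa_k:=|\xi_k|$. On functions $f(t)\cos(\xi_k\cdot x)$, the operator $P_0$ acts as
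\[
(\partial_t^2-\kappa_k^2)^m-\kappa_k^{2m}(t^p-\vartheta_k).
\]
Here $\vartheta_k=k^{-6}$ for $n=2$, and $\vartheta_k=\eta_k^2/\kappa_k^2=k^{-1/2}+O(k^{-3})$ for $n\ge3$.

We use the $k$th mode where $s:=k-t^{-2}$ lies in $[1,3]$. Define
\[
\delta_k:=\bigl(\tfrac p2k^{-1-p/2}\bigr)^{1/m},\qquad h_k:=\frac{k^{3/2}}{\kappa_k\delta_k},\qquad g_k(s):=\frac{t^p-\vartheta_k}{\delta_k^m}.
\]
Then $g_k\to s$ in $C^\infty[1,3]$. We have $\kappa_k\sim k^3$, and $\delta_k$ is of order $k^{-3/4}$ for $n\ge3$ and of order $k^{-7/8}$ for $n=2$. In both cases
\begin{equation}\label{e:scales}
\delta_k+h_k=O(k^{-1/2}),\qquad\kappa_{k+1}/\kappa_k-1=O(1/k)=o(\delta_k).
\end{equation}

Let $\partial_t\log f=\kappa_k(1+\delta_kz(s))$, and put $W:=z+2h_k(1-s/k)^{3/2}\partial_s$. Then $f^{-1}\partial_tf=\kappa_k(1+\delta_kW)$ as operators. So $P_0$ multiplies $f\cos(\xi_k\cdot x)$ by $\kappa_k^{2m}\delta_k^m\Psi_k(z)$, where
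\[
\Psi_k(z):=(2W+\delta_kW^2)^m1-g_k .
\]
This is $(2z)^m-g_k$ plus a differential polynomial in $z$ whose coefficients are $O(k^{-1/2})$ in $C^\infty$. Recall that $m$ is even, and put
\[
z^0:=-\tfrac12g_k^{1/m},\qquad z^{i+1}:=z^i-\frac{\Psi_k(z^i)}{2m(2z^0)^{m-1}} .
\]
By induction, $\Psi_k(z^i)=O(k^{-(i+1)/2})$ and $z^i-z^0=O(k^{-1/2})$ in $C^\infty$. Letting $i$ grow slowly with $k$, we obtain real functions $z_k$ with
\[
z_k\to-\tfrac12s^{1/m},\qquad\Psi_k(z_k)=O(k^{-\infty})\qquad\text{in }C^\infty[1,3].
\]
Let $f_k>0$ be the corresponding functions. They are determined up to constant factors.

\smallskip
\emph{Step 2. Passing from one mode to the next.} The modes $k$ and $k+1$ overlap where $s=k-t^{-2}\in[1,2]$. There \eqref{e:scales} gives
\[
\partial_t\log\frac{f_k}{f_{k+1}}=\frac{\kappa_k\delta_k}2\bigl((s+1)^{1/m}-s^{1/m}+o(1)\bigr).
\]
Hence $\partial_s\log(f_k/f_{k+1})\ge c/h_k\ge ck^{1/2}$ for $k\ge k_0$. Normalize successively by $f_{k+1}=f_k$ at $s=3/2$. Then
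\begin{equation}\label{e:dominate}
f_k\le e^{-c\sqrt k}f_{k+1}\ \text{ for }s\le\tfrac54,\qquad f_{k+1}\le e^{-c\sqrt k}f_k\ \text{ for }s\ge\tfrac74 .
\end{equation}

Take $\chi\in C_0^\infty(1,3)$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac54,\frac{11}4]$. Let $k_0$ be so large that $t_0:=(k_0-2)^{-1/2}<1/8$. For $0<t\le t_0$ put
\[
u:=\sum_{k\ge k_0}\chi(k-t^{-2})f_k(t)\cos(\xi_k\cdot x).
\]
On the $k$th overlap let $\phi:=f_k+f_{k+1}$. A mode is cut off only where \eqref{e:dominate} makes it negligible. So
\[
|\partial^\alpha u|\le k^{N_\alpha}\phi,\qquad|\partial^\alpha P_0u|=O(k^{-\infty})\,\phi .
\]
Since $\partial_s\log f_k$ is positive and of order $k^{3/2}$, we have $\phi\le C\exp(-ck^{5/2})$. Thus $u$ vanishes to infinite order at $t=0$.

Put $|u|_3^2:=\sum_{|\alpha|\le3}|\partial^\alpha u|^2$. On the $k$th overlap, $u$ is a sum of four exponentials in $x_1$, with the frequencies $\pm k^3$ and $\pm(k+1)^3$. A Vandermonde system recovers each of them from $u,\partial_{x_1}u,\partial_{x_1}^2u,\partial_{x_1}^3u$, with coefficients bounded by a power of $k$. The larger mode is not cut off. Hence $|u|_3\ge k^{-N}\phi$ for a fixed $N$. It follows that, for all $\alpha$ and $N$,
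\begin{equation}\label{e:tame}
|\partial^\alpha u|\le C_\alpha t^{-N_\alpha}|u|_3,\qquad|\partial^\alpha P_0u|\le C_{\alpha,N}\,t^N|u|_3 .
\end{equation}

\smallskip
\emph{Step 3. Closing up.} Near $t=t_0$ only the first mode is present. Extend $u$ to $[t_0,3t_0]$ in the form $f(t)\cos(\xi_{k_0}\cdot x)$, with $f>0$ symmetric about $2t_0$. Extend it to $[0,4t_0]$ by symmetry, and by zero outside. In $P_0$, replace $t^p$ by a smooth function of modulus $\le1/2$ which equals $t^p$ on $[0,t_0]$ and is symmetric about $2t_0$.

For $0<t<4t_0$ we have $|u|_3>0$, and we put
\[
P:=P_0-\frac{P_0u}{|u|_3^2}\sum_{|\alpha|\le3}(\partial^\alpha u)\,\partial^\alpha .
\]
Elsewhere we put $P:=P_0$. By \eqref{e:tame} the coefficients are smooth. The principal symbol is positive, $Pu=0$, and $u$ is temperate with $S=\{t=0\}\cup\{t=4t_0\}$.

The torus $\mathbb T^{n-1}$ embeds in $\R^n$ as a hypersurface. So we can place $l$ disjoint copies of $(-1,1)\times\mathbb T^{n-1}$ in the unit ball. Away from the supports of the solutions we join the copies of $P$ to the Euclidean $\Delta^m$ by a partition of unity. Positivity of the principal symbol is preserved.
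\end{proof}

The next lemma transfers the example to first order.

\begin{lemma}[Reduction to first order]\label{l:first}
Let $P$ be a real scalar elliptic operator of order $d$ on $\R^n$, and let $Pu=0$ with $u$ real. Then some real elliptic system of first order has a solution $U$ whose components are constant linear combinations of the $\partial^\alpha u$, $|\alpha|<d$, and include all of these derivatives.
\end{lemma}

\begin{proof}
The order $d$ is even. Write $P=\Delta^{d/2}-\sum_{|\alpha|\le d}a_\alpha\partial^\alpha$. Choose real matrices with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$, and put $\Dd:=\sum\gamma_i\partial_i$, so that $\Dd^2=\Delta$. For each $\alpha\ne0$ fix a factorization $\partial^\alpha=\partial_{i(\alpha)}\partial^{\alpha^-}$. For unknown vectors $U_{j,\alpha}$, $j+|\alpha|<d$, consider the square system
\begin{align*}
\Dd U_{j,\alpha}&=\partial_{i(\alpha)}U_{j+1,\alpha^-}&&(\alpha\ne0),\\
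\Dd U_{j,0}&=U_{j+1,0}&&(j<d-1),\\
\Dd U_{d-1,0}&=a_0U_{0,0}+\sum_{\alpha\ne0}a_\alpha\partial_{i(\alpha)}U_{0,\alpha^-}.
\end{align*}
It is solved by $U_{j,\alpha}=\Dd^j\partial^\alpha(ue)$, where $e$ is a basis vector.

Let $U$ lie in the kernel of the principal symbol at a real $\zeta\ne0$, and put $\gamma:=\sum\gamma_i\zeta_i$. The first two lines give $U_{j,\alpha}=\zeta^\alpha\gamma^{-|\alpha|}U_{j+|\alpha|,0}$, and $U_{j,0}=0$ for $j<d-1$. The third line, multiplied by $\gamma^{d-1}$, becomes
\[
\Bigl(|\zeta|^d-\sum_{|\alpha|=d}a_\alpha\zeta^\alpha\Bigr)U_{d-1,0}=0 .
\]
Since $P$ is elliptic, $U=0$.
\end{proof}

\section{The Schwartz Conjecture}\label{s:schwartz}

We take inner solutions with respect to the closed unit ball $M_0\subset\R^n$. An inner solution extends by zero to a smooth solution on $\R^n$. So weak UCP implies $Z_0(A)=\{0\}$.

\begin{theorem}[Failure of the Schwartz Conjecture]\label{t:schwartz}
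Let $n\ge2$ and $l\ge1$. There is an elliptic operator $A$ on $\R^n$ with real smooth coefficients such that
\begin{enumerate}
\item $A$ has weak UCP;
\item $Z_0(A^t)$ has dimension $l$ and consists of functions with compact support in the open unit ball.
\end{enumerate}
The operator can be chosen as a first order system. It can also be chosen scalar, of any even order $d\ge4$ if $n\ge3$, and of any even order $d\ge16$ if $n=2$.

For first order systems, $\bigl(\dim Z_0(A),\dim Z_0(A^t)\bigr)$ can be any pair of nonnegative integers.
\end{theorem}

\begin{proof}
Take $P$ and $u$ from Proposition \ref{p:example}. In the scalar case, start with the operator $A$ for which $A^t=\Delta^{d/2-m}P$. In the first order case, let $A^t$ be the system of Lemma \ref{l:first}, and write $u$ for its solution $U$. In both cases $u$ is temperate.

Define $A_b$ by \eqref{e:Q}, with real $\theta_i$ and the Euclidean metric on jets. Let $u_1,\dots,u_l$ be the restrictions of $u$ to the components of $\{\jet u\ne0\}$, extended by zero. They belong to $Z_0(A_b^t)$ for every $b$.

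The operators $A_b^t\colon H^d_0(M_0)\to L^2(M_0)$ have closed range and finite-dimensional kernel. So $\dim Z_0(A_b^t)$ is upper semi-continuous in $b$, and hence locally constant on an open dense set. By Theorem \ref{t:main} we can choose $b$ in this set such that $A_b$ has weak UCP. It remains to show that the $u_i$ span $Z_0(A_b^t)$.

The equation $A_bv=0$ has a nonzero smooth solution on $M_0$, since its Calder\'on projection has a nonzero symbol \cite{Se}. By weak UCP, $v\ne0$ on a dense subset of $M_0$.

Let $u'\in Z_0(A_b^t)$ be real. Add $s\beta$ to the component $b_i$, where $\beta$ is a real test function in the open ball minus $S$. For small $s$ the dimension of the kernel does not change. So the perturbed operators have inner solutions $u'_s$ with $u'_s\to u'$ as $s\to0$. Green's formula gives
\[
0=\bigl((A_b^t+s\beta\theta_i\pi\,\jet)u_s',v\bigr)=s\,(\beta\theta_i\pi\,\jet u_s',v).
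\]
Divide by $s$ and let $s\to0$. As $\beta$ and $i$ are arbitrary, we find $\pi\,\jet u'=0$ outside $S$.

Thus $u'$ vanishes outside $\supp u$, and $\jet u'=\varphi\,\jet u$ on $\{\jet u\ne0\}$ with a smooth real function $\varphi$. If $d\ge2$, comparing first derivatives gives $u\,d\varphi=0$. If $d=1$, the equation $A_b^t(\varphi u)=0$ says that the principal symbol at $d\varphi$ annihilates $u$. In both cases $d\varphi=0$ wherever $u\ne0$, and such points are dense in $\{\jet u\ne0\}$. So $\varphi$ is constant on each component, as required.

Call the resulting first order system $A^{(l)}$, and put $A^{(0)}:=\Dd$. Then $A^{(l)}\oplus(A^{(k)})^t$ realizes the pair $(k,l)$.
\end{proof}

\begin{rem}
(a) A real scalar elliptic operator has even order, and in order two both $A$ and $A^t$ have weak UCP \cite{Ar}. So for $n\ge3$ Theorem \ref{t:schwartz} covers all orders in which a real scalar counterexample can exist.

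(b) The two dimension hypotheses in \cite{BDZZ} are independent. Let $A$ be as in Theorem \ref{t:schwartz}. By semi-continuity, $Z_0(A+b)=\{0\}$ for all small potentials $b$. On the other hand, $\dim Z_0(A^t+b)$ equals $l$ at $b=0$, and it vanishes for generic $b$ by Corollary \ref{c:potential}.

(c) We make no claim about continuation from a zero of infinite order, nor about coefficients which are merely bounded. The order $16$ in the plane comes from our choice of example, and we have not tried to lower it.
\end{rem}

\appendix
\section{Two general estimates}

\subsection{Singular values of restriction maps}

\begin{lemma}\label{l:widths}
Let $U\subset\R^n$ be a ball of diameter $\le1$. Let $P$ be a system of order $d$ on $U$ with coefficients bounded by $C_0$, such that $\|\phi\|_{H^d}\le C_0\|P\phi\|_{L^2}$ for all $\phi\in H^d_0(U)$. Let $\Lambda\ge2$, and let $D$ be a ball with $\Lambda D\subset U$. Then the singular values of the restriction map $X_P(\Lambda D)\to X_P(D)$ satisfy $s_j\le1$ and
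\[
s_j\le\Lambda^{-cj^{1/(n-1)}}\qquad\text{for }j\ge j_0 .
\]
Here $c>0$ and $j_0$ depend only on $n$, $d$, $C_0$ and the size of the system.
\end{lemma}

\begin{proof}
Let $L\ge1$ be an integer. Consider two concentric balls $D'\subset D''\subset U$ with radii $\rho$ and $2^{1/L}\rho=\rho+3\delta$. Then $\delta$ is comparable to $\rho/L$. Let $\Sigma$ be the shell between the radii $\rho+\delta$ and $\rho+2\delta$. Choose $\chi$ equal to $1$ on the ball enclosed by $\Sigma$ and to $0$ beyond $\Sigma$, with $|\partial^\alpha\chi|\le C\delta^{-|\alpha|}$. For $h\in X_P(D'')$ we get
\begin{equation}\label{e:shell}
\|h\|_{H^d(D')}\le\|\chi h\|_{H^d}\le C\sum_{i<d}\delta^{i-d}\|\nabla^ih\|_{L^2(\Sigma)},
\end{equation}
because $P(\chi h)=[P,\chi]h$.

For small $\kappa>0$, cover $\Sigma$ by at most $C\kappa^{-n}L^{n-1}$ grid cubes of side $\kappa\delta$ contained in $D''$. Suppose that all derivatives of $h$ of order $<d$ have mean zero on each of these cubes. By Poincar\'e's inequality, the right hand side of \eqref{e:shell} is then at most $C\kappa\|h\|_{H^d(D'')}$. Fix $\kappa$ with $C\kappa\le1/2$. We see that restriction from $D''$ to $D'$ is a compact contraction with at most $J_0:=C'L^{n-1}$ singular values larger than $1/2$, for a fixed integer $C'$.

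Restriction from $\Lambda D$ to $D$ is a product of $m=L\lfloor\log_2\Lambda\rfloor$ such maps and one more contraction. The product of the first $2J_0$ singular values is the norm of an exterior power, and so it is submultiplicative. Hence
\[
s_{2J_0}^{2J_0}\le s_1\cdots s_{2J_0}\le2^{-J_0m},\qquad\text{so that}\qquad s_{2J_0}\le2^{-m/2}\le\Lambda^{-L/4}.
\]
Given $j\ge2C'$, take the largest $L$ with $2C'L^{n-1}\le j$.
\end{proof}

\subsection{Logarithmic derivatives}

\begin{lemma}\label{l:logder}
Let $T\ge1$. Let $f_0$ and $f_1$ be holomorphic and bounded by $e^T$ for $|z|<5$, and let $f_0$ be real and $\ge1$ on $[-1,1]$. Then $f:=f_1/f_0$ satisfies
\[
\int_{-1}^1\frac{|f'(t)|}{|f(t)|+e^{-T}}\,dt\le CT^2
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The real and imaginary parts of $f_1|_{[-1,1]}$ extend holomorphically with the same bound. So we may assume that $f$ is real on $[-1,1]$. There $|f|\le e^T$. For $|y|\le e^T$, let $N(y)$ be the number of solutions of $f(t)=y$ in $[-1,1]$. Jensen's formula for $f_1-yf_0$ gives
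\[
N(y)\le C\Bigl(T+\log_+\frac1{|y-f(0)|}\Bigr).
\]
By a change of variables, our integral equals $\int_{|y|\le e^T}N(y)\,(|y|+e^{-T})^{-1}dy$. The part where $|y-f(0)|\ge e^{-T}$ contributes at most $CT^2$. The rest contributes at most $Ce^T\int_0^{e^{-T}}(T-\log y)\,dy\le CT$.
\end{proof}

\end{document}
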